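\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,tikz}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\ee}{\mathbf e}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\an}[1]{\langle #1\rangle}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\newcommand{\gam}[1]{\begin{tikzpicture}[scale=.7,baseline=-.1cm]
\draw (0,0)--(2,0) (3,.5)--(2,0)--(3,-.5);
\node at (0,.35) {$\star$};
\foreach \x in {0,1,2} {\fill (\x,0) circle (.08);}
\fill (3,.5) circle (.08); \fill (3,-.5) circle (.08);
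\foreach \y in {#1} {\draw (3,.5)--(4,\y)--(3,-.5) (4,\y)--(6,\y);
\foreach \x in {4,5,6} {\fill (\x,\y) circle (.08);}}
\end{tikzpicture}}

\title{2-supertransitive subfactors at index $k+1+\sqrt{k^2+1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The graph 2D2 is the case $k=2$ of a sequence of graphs $\Gamma_k$. We prove that $\Gamma_k$ is the principal graph of a subfactor exactly when $k$ is even. To do so we construct a $3^G$ subfactor for every cyclic group $G$ and for every $G=\Z/2\times\Z/2m$. For groups of even order only finitely many were known. We also place 4442 in an infinite family. The construction starts from the finite quantum dilogarithms of Radchenko and Wheeler, and unitarity comes from their proof of Stark's conjecture for real quadratic fields.
\end{abstract}

\section{Introduction}

Subfactor planar algebras have been classified up to index $5\frac14$ \cite{AMP}. Among the examples at index $3+\sqrt5$ are 2D2 and 4442. Morrison and Penneys \cite{MP} constructed 2D2 inside a graph planar algebra, and showed that it and 4442 (constructed in \cite{MPspoke}) are each determined by their principal graphs. Izumi \cite{Izu18} obtained both as orbifolds of $3^G$ subfactors with $|G|=4$. Here a $3^G$ subfactor has as its principal graph the star $3^n$ with $n=|G|$ legs of length 3, and $G$ is the group of invertible objects at the ends of the legs.

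Grossman and Izumi \cite[\S1]{GI} suggested that these examples begin infinite families. The purpose of this article is to construct such families.

Let $\Gamma_k$ be the complete bipartite graph $K_{2,k}$ with a tail of length 2 attached to each of the $k$ vertices on one side, rooted at the end of a tail:
\[
\text{2D2}=\Gamma_2=\gam{0}\qquad\qquad \Gamma_4=\gam{-.8,0,.8}
\]

\begin{thm}\label{thm:2D2}
There is a subfactor planar algebra with principal graph $\Gamma_k$ if and only if $k$ is even. Its index is $k+1+\sqrt{k^2+1}$. When $4\mid k$ there are at least two non-isomorphic ones.
\end{thm}

Thus the existence statement of \cite{MP} extends to every $k$ that the graph's dimensions allow, while the uniqueness statement fails for infinitely many $k$. We deduce Theorem \ref{thm:2D2} from the following.

\begin{thm}\label{thm:3G}
Let $G$ be a finite cyclic group, or $\Z/2\times\Z/2m$ with $m\ge1$, and let $n=|G|$. There is a $3^G$ subfactor, of index $\frac12(n+2+\sqrt{n^2+4})$, whose principal even part is a unitary generalized Haagerup category. In particular $3^n$ is a principal graph for every $n\geq1$.
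\end{thm}

For $t\ge1$, define a graph $\Delta_t$ as follows. Take three copies of the star $3^t$. Add $t(t^2+2)/3$ vertices, each joined to the three centres and each carrying a tail of length 2. The root is the end of a leg of one of the stars. Then $\Delta_1$ is 4442.

\begin{thm}\label{thm:4442}
For every $t\ge1$ there is a subfactor planar algebra with principal graph $\Delta_t$. Its index is $1+\big(\frac12(t+\sqrt{t^2+4})\big)^3$.
\end{thm}

Izumi reduced the construction of these $3^G$ subfactors to polynomial equations, for odd order in \cite{Izu01} and in general in \cite{Izu18}. For even order, the groups known to occur were $\Z/n$ with $n\le10$, $\Z/2\times\Z/2$ and $\Z/2\times\Z/4$ \cite{Izu18,GIS,GI}. These give $\Gamma_2$, $\Gamma_4$ and $\Delta_1$.

For odd cyclic groups, Evans and Gannon \cite{EG} treated further small orders. Recently Huang \cite{Huang} and Gannon--Schopieray--Yadav \cite{GSY} solved the equations for all odd orders, leaving unitarity open in general. Unitarity can be read off from Theorem \ref{thm:Stark} below, so we claim Theorem \ref{thm:3G} as new only for even $n$. Schopieray--Wang--Yu \cite{SWY} obtain fusion categories with related fusion rules for even cyclic groups. These have no self-dual non-invertible simple object, so they are not principal even parts of $3^G$ subfactors.

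Our proof has three steps.
\begin{enumerate}
\item We take the Radchenko--Wheeler dilogarithm of $X^2$, where $X$ is an integer matrix of determinant $-1$ and trace $n$. It is a function on $(\Z/n)^2$, and we show that it equals 1 on the nonzero elements of a Lagrangian subgroup.
\item We Fourier transform along that subgroup. The result satisfies Izumi's equations with all signs removed, but it is periodic only up to sign.
\item We show that this failure of periodicity produces exactly the signs that Izumi's equations require for groups of even order.
\end{enumerate}
The idea behind the second step is the passage from near-group categories to Haagerup categories by de-equivariantization, due to Ostrik and Izumi \cite[\S12]{Izu17}; see also \cite{GSY}. The orbifold constructions in the last two sections are Izumi's \cite[\S8]{Izu18}.

Besides Izumi's reconstruction theorem, we rely on two recent preprints of Radchenko and Wheeler \cite{RW,RWStark}. What we use from them is stated in Section \ref{sec:RW}.

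We do not count the subfactors with a given graph, and we do not prove the following converse to Theorem \ref{thm:3G}.

\begin{conj}
If the principal even part of a $3^G$ subfactor is a generalized Haagerup category, then $G$ is one of the groups in Theorem \ref{thm:3G}.
\end{conj}

It is known that $\Z/3\times\Z/3$ does not occur \cite{EG}, and that $G$ has 2-rank at most 2 if every $\id\oplus\alpha_g\rho$ is a Q-system \cite{GI}.

\section{Background}

Recall that a connected Q-system $Q$ in a unitary fusion category $\cC$ gives a subfactor planar algebra of index $\dim Q$. Its principal graph is the component of the unit object in the graph of the free module functor $\cC\to\cC_Q$. We write $(\mu,\mu')$ for the space of morphisms from $\mu$ to $\mu'$.

\subsection{Generalized Haagerup categories}

Let $G$ be an abelian group of order $n$, and let $d=\frac12(n+\sqrt{n^2+4})$. Then $d$ is irrational and $d^2=nd+1$. Izumi's equations concern signs $\epsilon_h(g)$ and complex numbers $A_g(h,k)$ indexed by $G$. We take his cube roots of unity $\eta_g$ to be 1.
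\begin{gather}
\epsilon_{h+k}(g)=\epsilon_h(g)\epsilon_k(g+2h),\qquad \epsilon_h(0)=1,\tag{I1}\\
\textstyle\sum_h A_g(h,0)=-1/d,\qquad A_0(h,0)=\delta_{h,0}-1/(d-1),\tag{I2}\\
\textstyle\sum_h A_g(h-g,k)\overline{A_{g'}(h-g',k)}=\delta_{g,g'}-\delta_{k,0}/d,\tag{I3}\\
A_{g+2h}(p,q)=\epsilon_h(g)\epsilon_h(g+p)\epsilon_h(g+q)\epsilon_h(g+p+q)A_g(p,q),\tag{I4}\\
A_g(k,h)=\overline{A_g(h,k)},\tag{I5}\\
\begin{aligned}
A_g(h,k)&=A_g(-k,h-k)\,\epsilon_{-k}(g+h)\epsilon_{-k}(g+k)\epsilon_{-k}(g+h+k)\\
&=A_g(k-h,-h)\,\epsilon_{-h}(g+h)\epsilon_{-h}(g+k)\epsilon_{-h}(g+h+k),
\end{aligned}\tag{I6}\\
A_g(h,k)=A_{g+h}(h,k)\epsilon_h(g)\epsilon_h(g+k)=A_{g+k}(h,k)\epsilon_k(g)\epsilon_k(g+h),\tag{I7}\\
\begin{aligned}
&\textstyle\sum_l A_g(x+y,l)A_{g-p+x}(-x,l+p)A_{g-q+x+y}(-y,l+q)\\
&\quad=A_g(p+x,q+x+y)A_{g-p}(q+y,p+x+y)\,\epsilon_p(g-p+x)\epsilon_{p+x}(g-p+q+y)\\
&\qquad\times\epsilon_q(g-q+x+y)\epsilon_{q+y}(g-q+x)-\delta_{x,0}\delta_{y,0}/d.
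\end{aligned}\tag{I8}
\end{gather}
The second equation in (I2) is the Q-system condition.

\begin{thm}[{\cite[\S\S4--8]{Izu18}; see also \cite[\S2]{GI}}]\label{thm:Izumi}
Given a solution of \textup{(I1)--(I8)}, there are a type III factor $\cM$, an outer action $\alpha$ of $G$ on $\cM$, and an irreducible endomorphism $\rho$ of $\cM$ with the following properties.
\begin{enumerate}
\item We have $\alpha_g\rho=\rho\alpha_{-g}$. The $2n$ endomorphisms $\alpha_g$, $\alpha_g\rho$ are the distinct simple objects of a unitary fusion category $\cC$, a generalized Haagerup category.
\item There are Cuntz isometries $S\in(\id,\rho^2)$ and $T_g\in(\alpha_g\rho,\rho^2)$ with $\alpha_h(S)=S$ and $\alpha_h(T_g)=\epsilon_h(g)T_{g+2h}$. In particular $\rho^2\cong\id\oplus\bigoplus_g\alpha_g\rho$.
\item The object $\id\oplus\rho$ is a Q-system, with multiplication built from $S$ and $T_0$.
\item If $\vartheta\in\operatorname{Aut}(G)$ preserves $\epsilon$ and $A$, then $S\mapsto S$, $T_g\mapsto T_{\vartheta(g)}$ defines an action of the group generated by $\vartheta$ on $\cC$. It fixes $\rho$ and sends $\alpha_g$ to $\alpha_{\vartheta(g)}$.
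\end{enumerate}
\end{thm}

\subsection{Finite quantum dilogarithms}\label{sec:RW}

We follow \cite[\S\S1--2]{RW}. Put $\ee(x)=e^{2\pi ix}$. For $\operatorname{Im}\tau>0$ let $\psi(z;\tau)=\prod_{l\ge0}(1-\ee(z+l\tau))$, and extend this to the lower half plane by
\begin{equation}\label{eq:psi}
\psi(z;-\tau)=\psi(z+\tau;\tau)^{-1}.
\end{equation}
For $\gamma=\mat abce\in SL_2(\Z)$ and $m,k\in\Z$, put $j=c\tau+e$ and
\[
\Phi_{\gamma,m,k}(z;\tau)=\frac{\psi(z+m\tau;\tau)}{\psi(z/j+k\gamma\tau;\gamma\tau)}.
\]
This function continues meromorphically to the region $j\notin(-\infty,0]$, and it is holomorphic and nonzero at points with $z\notin\Z+\Z\tau$. Directly from the definition,
\begin{gather}
\Phi_{\gamma,m,k}(z+1;\tau)=\Phi_{\gamma,m,k-c}(z;\tau),\qquad
\Phi_{\gamma,m,k}(z+\tau;\tau)=\Phi_{\gamma,m+1,k+e}(z;\tau),\label{eq:shift1}\\
\Phi_{\gamma,m+1,k}=\frac{\Phi_{\gamma,m,k}}{1-\ee(z+m\tau)},\qquad
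\Phi_{\gamma,m,k+1}=\big(1-\ee(z/j+k\gamma\tau)\big)\Phi_{\gamma,m,k}.\label{eq:shift2}
\end{gather}

Now suppose that $c>0$ and $\operatorname{tr}\gamma=N+2>2$. Let $\nu>1$ be the larger eigenvalue of $\gamma$, and let $\tau$ be the fixed point with $c\tau+e=\nu$. Let $V=\Z^2$, written as row vectors, and put $\omega(u,v)=u_1v_2-u_2v_1$. The group $W=V/V(\gamma-1)$ has order $N$. It carries a quadratic form and the associated symmetric bicharacter
\[
\an u=(-1)^{u_1+u_2+u_1u_2}\,\ee\Big(\frac{\omega(u\gamma,u)}{2N}\Big),\qquad
\an{u;v}=\frac{\an{u+v}}{\an u\an v}=\ee\Big(\frac{\omega(u\gamma-u,v)}N\Big).
\]
Let $\mu$ be the multiplier of the Dedekind eta function at $\gamma$, a root of unity. Define $F^\pm(0)=\nu^{\pm1/2}$, and for $u\neq0$ in $W$ define
\[
F^\pm(u)=F(u)=\mu\,\Phi_{\gamma,u_1,0}(z_u;\tau),\qquad z_u=\frac{u_1\tau+u_2}{\nu^{-1}-1}.
\]

\begin{thm}[{\cite[Theorems 1 and 2]{RW}}]\label{thm:RW}
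The functions $F^\pm$ are well defined on $W$ and take algebraic values. They satisfy
\begin{gather}
F^+(u)F^-(-u)=\an u^{-1},\label{eq:refl}\\
\frac1{\sqrt N}\sum_{x\in W}\an{x;u}F^+(x)=\frac\mu{F^-(u)},\label{eq:four}\\
\frac1{\sqrt N}\sum_{x\in W}\an{x;u}\frac{F^+(x)}{F^-(x+v)}=\frac{F^+(u+v)}{F^-(u)F^-(v)}\qquad\text{for }(u,v)\ne(0,0).\label{eq:five}
\end{gather}
\end{thm}

The next statement is a consequence of Radchenko and Wheeler's proof of the rank one Stark conjecture for real quadratic fields. We quote it in the form recorded by Garoufalidis, Radchenko and Wheeler in \cite[\S1.2]{GRW}.

\begin{thm}[\cite{RWStark}]\label{thm:Stark}
If $\sigma\in\operatorname{Gal}(\overline\Q/\Q)$ satisfies $\sigma(\nu)=\nu^{-1}$, then $|\sigma(F(u))|=1$ for all $u\ne0$ in $W$.
\end{thm}

\section{The dilogarithm of a square}\label{sec:square}

\begin{nota}\label{nota}
Fix an integer matrix $Y=\mat abce$ with determinant $-1$, trace $t\ge1$ and $c>0$, and fix an odd integer $r\ge1$. (Only Section \ref{sec:4442} needs $r>1$.) Let $\xi>1$ be the positive eigenvalue of $Y$. Put
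\[
X=Y^r,\qquad n=\operatorname{tr}X,\qquad d=\xi^r,\qquad \gamma=X^2=nX+1.
\]
Then $d^2=nd+1$. Section \ref{sec:RW} applies to $\gamma$, with $N=n^2$, $\nu=d^2$ and $W=V/nV$. Its fixed point $\tau$ is the fixed point of $Y$ with $c\tau+e=\xi$. Put
\[
M=V(X+1),\qquad G=V/M,\qquad H=M/nV\subset W.
\]
Here $nV\subset M$ because $(X-1)(X+1)=nX$. Since $\det(X+1)=n$, both $G$ and $H$ have order $n$. Finally, define a bicharacter on $V$ by
\[
\beta(u,v)=(-1)^{u_1v_1+u_2v_2+u_1v_2}\;\ee\Big(\frac{\omega(u(X+1),v)}{2n}\Big).
\]
\end{nota}

\begin{lem}\label{lem:beta}
For $u,v\in V$ and $m\in M$,
\[
\beta(u,u)=\an u,\qquad \beta(u,v)\beta(v,u)=\an{u;v},\qquad \beta(u,m)=\pm1,\qquad \an m=1.
\]
The subgroup $H$ is its own orthogonal complement in $W$, and
\begin{equation}\label{eq:coset}
\an x=\an u^{-1}\an{x;u}\qquad\text{for }x\in u+H.
\end{equation}
\end{lem}

\begin{proof}
The first identity holds because $\omega(u\gamma,u)=n\,\omega(uX,u)$, and the second is its polarization. Write $m=w(X+1)$. Then $\omega(u(X+1),m)=n\,\omega(u,w)$, so $\beta(u,m)=\pm1$.

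The sign $s(u)=(-1)^{u_1+u_2+u_1u_2}$ equals 1 exactly on $2V$, so $s(wX)=s(w)$. It satisfies $s(u+v)=s(u)s(v)(-1)^{\omega(u,v)}$. Hence $s(m)=(-1)^{\omega(wX,w)}$, and
\[
\an m=\beta(m,m)=s(m)(-1)^{\omega(m,w)}=1.
\]
The pairing $\an{u;v}=\ee(\omega(uX,v)/n)$ is nondegenerate on $W$, and $H$ is isotropic of order $n$, so $H^\perp=H$. For $h\in H$ we have $\an{u+h}=\an u\an{u;h}$ and $\an{u;u}=\an u^2$, which gives \eqref{eq:coset}.
\end{proof}

The next lemma will give the Q-system. On absolute values, its last assertion is a form of Yamamoto's sign rule for Shintani invariants \cite{Yam}. We need the phases as well.

\begin{lem}\label{lem:symmetry}
We have $\mu=1$ and $F(h)=1$ for all $h\in H\setminus\{0\}$. Moreover $F(u)F(uY)=1$ for all $u\ne0$ in $W$.
\end{lem}

\begin{proof}
Let $Y^\flat=\mat{-a}{-b}ce\in SL_2(\Z)$. For a non-real variable $\tau_0$ we have $Y^\flat\tau_0=-Y\tau_0$, so \eqref{eq:psi} gives
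\[
\Phi_{Y^\flat,m,1-k}(z_0;\tau_0)=\psi(z_0+m\tau_0;\tau_0)\,\psi(z_1+k\tau_1;\tau_1),
\]
where we set $\tau_{i+1}=Y\tau_i$ and $z_{i+1}=z_i/(c\tau_i+e)$. For any integers $m_0,\dots,m_{2r}$, the following product therefore telescopes:
\begin{equation}\label{eq:tele}
\prod_{i=0}^{2r-1}\Phi_{Y^\flat,m_i,1-m_{i+1}}(z_i;\tau_i)^{(-1)^i}=\Phi_{\gamma,m_0,m_{2r}}(z_0;\tau_0).
\end{equation}
By analytic continuation this holds at $\tau_0=\tau$, provided $z_0\notin L:=\Z+\Z\tau$. There $\tau_i=\tau$ and $z_i=\xi^{-i}z_0$. Note that $\xi L=L$.

For real $x,y\notin L$ with $x-\xi y\in L$, define $P(x,y)=\Phi_{Y^\flat,m,1-k}(z;\tau)$, where $(z,m,k)$ is chosen so that
\[
z+m\tau\equiv x,\qquad z/\xi+k\tau\equiv y\pmod\Z.
\]
Such a triple exists with $z=\xi y$ and $k=0$. Two such triples have values of $z$ differing by an element of $L$. By \eqref{eq:shift1} we may make these values equal, and then $m$ and $k$ agree because $\tau$ is irrational. So $P$ is well defined, and it is 1-periodic in each variable. By \eqref{eq:shift2},
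\begin{equation}\label{eq:P}
P(x+\tau,y)=\frac{P(x,y)}{1-\ee(x)},\qquad P(x,y+\tau)=\frac{P(x,y)}{1-\ee(y)}.
\end{equation}

Let $u\ne0$ in $W$. Then $z_u\notin L$, and $z_u+u_1\tau\equiv\xi^{-2r}z_u$ modulo $\Z$. So \eqref{eq:tele}, with $m_0=u_1$ and $m_{2r}=0$, gives
\begin{equation}\label{eq:cyclic}
F(u)=\mu\prod_{i\in\Z/2r}P(x_i,x_{i+1})^{(-1)^i}
\end{equation}
for some $x_i\in\xi^{-i}z_u+L$. Each $x_i$ occurs in two factors with opposite exponents. Hence by \eqref{eq:P}, formula \eqref{eq:cyclic} holds for every choice of $x_i\in\xi^{-i}z_u+L$.

Since $z_{uY}=\xi z_u$, replacing $u$ by $uY$ shifts the index $i$ by one and inverts the product. Thus $F(u)F(uY)=\mu^2$. If $u\in M$, then $u(X-1)\in nV$, so $(d-1)z_u\in L$ and we may choose $x_{i+r}=x_i$. As $r$ is odd, the factors then cancel in pairs, and $F(u)=\mu$.

Finally, sum \eqref{eq:four} over $u\in H$. By \eqref{eq:refl} and Lemma \ref{lem:beta}, this gives $\sum_{H}F^+=\mu\sum_HF^+$. The sum equals $d+(n-1)\mu$, which is nonzero because $d>n$. So $\mu=1$.
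\end{proof}

\begin{defn}
Fix $\sigma\in\operatorname{Gal}(\overline\Q/\Q)$ with $\sigma(d)=-1/d$, and put $E=\sigma\circ F^+$. From now on $\beta$, $\an{\cdot}$ and $\an{\cdot\,;\cdot}$ denote the images of these functions under $\sigma$. Lemma \ref{lem:beta} is unaffected.
\end{defn}

\begin{prop}\label{prop:E}
The function $E$ on $W$ satisfies $E(0)=-1/d$, $E=1$ on $H\setminus\{0\}$, and
\begin{gather}
|E(u)|^2=1-\frac nd\,\delta_{u,0},\qquad \overline{E(u)}=\an uE(-u),\label{eq:E1}\\
\frac1n\sum_{x\in W}E(x)\an{x;u}=\an uE(-u),\label{eq:E2}\\
E(u)E(v)E(-u-v)=\frac1{n\an u\an v}\sum_{w+w'=v}E(w)E(w')\an{w'}\an{w;u}^{-1}-\frac{n^2}d\,\delta_{u,0}\delta_{v,0}.\label{eq:E3}
\end{gather}
\end{prop}

\begin{proof}
The values on $H$ come from $F^+(0)=d$ and Lemma \ref{lem:symmetry}. Equation \eqref{eq:E1} follows from Theorem \ref{thm:Stark} and \eqref{eq:refl} for $u\neq0$, and from $d^{-2}=1-n/d$ for $u=0$.

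By \eqref{eq:refl} we have $1/F^-(u)=\an uF^+(-u)$ for all $u$. Substitute this into \eqref{eq:four}, and into \eqref{eq:five} at $(-u,-v)$, and apply $\sigma$. Since $\sqrt N=n$ is rational, we obtain \eqref{eq:E2}, and \eqref{eq:E3} for $(u,v)\neq(0,0)$. At $u=v=0$, equation \eqref{eq:E3} reads $-d^{-3}=(n-1/d)-n^2/d$, which follows from $d^{-2}=1-n/d$.
\end{proof}

\section{The structure constants}\label{sec:B}

\begin{defn}
For $a,b\in V$, put
\[
Z(a,b)=\frac1n\sum_{x\in a+H}E(x)\an{x;b},\qquad B(a,b)=\beta(b,a)^{-1}Z(a,b).
\]
\end{defn}

We write $1_M$ for the indicator function of $M$. A sum over $G$ means a sum over any set of representatives in $V$.

\begin{lem}\label{lem:linear}
For $a,b\in V$ and $m\in M$,
\begin{gather}
B(a+m,b)=\beta(b,m)B(a,b),\qquad B(a,b+m)=\beta(a,m)B(a,b),\label{eq:B1}\\
B(a,b)=B(-b,a-b)=B(b-a,-a),\label{eq:B2}\\
\overline{B(a,b)}=B(b,a),\label{eq:B3}\\
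B(b,0)=1_M(b)-1/(d-1).\label{eq:B4}
\end{gather}
\end{lem}

\begin{proof}
We have $Z(a+m,b)=Z(a,b)$ and $Z(a,b+m)=\an{a;m}Z(a,b)$. So \eqref{eq:B1} follows from Lemma \ref{lem:beta}.

Multiply \eqref{eq:E2} by $\an{u;a}^{-1}/n$ and sum over $u\in b+H$. As $H^\perp=H$, the left side becomes $\an{a;b}^{-1}Z(a,b)$. By \eqref{eq:coset}, the right side becomes $\an b^{-1}Z(-b,a-b)$. Hence
\[
B(a,b)=\beta(a,b)\beta(b,b)^{-1}Z(-b,a-b)=B(-b,a-b).
\]
Applying this twice gives the rest of \eqref{eq:B2}.

By \eqref{eq:E1} and \eqref{eq:coset}, $\overline{Z(a,b)}=\an a^{-1}Z(-a,b-a)$. Thus $\overline{B(a,b)}=B(-a,b-a)$, which is $B(b,a)$ by \eqref{eq:B2}.

Lastly, the values of $E$ on $H$ give $B(0,b)=1_M(b)-(1+d^{-1})/n$, and $(1+d^{-1})/n=1/(d-1)$. Now use \eqref{eq:B3}.
\end{proof}

\begin{lem}\label{lem:quadratic}
Let $a,k\in V$, and suppose that $a=0$ or $a\notin M$. Then
\[
\sum_{l\in G}B(k,l+a)\overline{B(k,l)}=\delta_{a,0}-\beta(a,k)^{-1}1_M(k)/d.
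\]
\end{lem}

\begin{proof}
The pairing identifies $G$ with the dual group of $H$. By orthogonality of characters, the sum is $\beta(a,k)^{-1}\frac1n\sum_{x\in k+H}|E(x)|^2\an{x;a}$. Apply \eqref{eq:E1}.
\end{proof}

\begin{lem}\label{lem:cubic}
For all $x,y,p,q\in V$,
\begin{multline*}
\sum_{l\in G}B(x+y,l)B(-x,l+p)B(-y,l+q)\\
=B(p+x,q+x+y)B(q+y,p+x+y)-\beta(p,x)\beta(q,y)1_M(x)1_M(y)/d.
\end{multline*}
\end{lem}

\begin{proof}
The three prefactors on the left multiply to $\beta(p,x)\beta(q,y)$. After expanding the three $Z$'s, the sum over $l$ forces the three arguments of $E$ to add up to zero. So the left side is
\[
\frac{\beta(p,x)\beta(q,y)}{n^2}\sum_{u\in-x+H}\ \sum_{v\in-y+H}E(u)E(v)E(-u-v)\an{u;p}\an{v;q}.
\]
Insert \eqref{eq:E3}. Its last term contributes the last term of the lemma.

In the remaining sum, \eqref{eq:coset} gives $\an u^{-1}=\an x\an{u;x}$ and $\an v^{-1}=\an y\an{v;y}$. The sum over $u$ is then
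\[
\sum_{u\in-x+H}\an{u;p+x-w}=
\begin{cases}n\an{x;w-p-x}&\text{if }w\in p+x+H,\\0&\text{otherwise.}\end{cases}
\]
Put $b=p+x+y$. Then $w'=v-w$ runs over $-b+H$, where $\an{w'}=\an b^{-1}\an{w';-b}$. The sums over $w$ and $w'$ separate, and we obtain
\[
\beta(p,x)\beta(q,y)\an x\an y\an b^{-1}\an{x;p+x}^{-1}\;Z(p+x,q+x+y)\,Z(-b,q+y-b).
\]
By the definition of $B$ and \eqref{eq:B2},
\begin{align*}
Z(p+x,q+x+y)&=\beta(x,p+x)\beta(q+y,p+x)\,B(p+x,q+x+y),\\
Z(-b,q+y-b)&=\an b\,\beta(q+y,b)^{-1}B(q+y,b).
\end{align*}
The total scalar in front of the two $B$'s is therefore
\[
\frac{\beta(p+x,x)\beta(x,p+x)}{\an{x;p+x}}\cdot\frac{\beta(q+y,y)\beta(q+y,p+x)}{\beta(q+y,b)}=1.\qedhere
\]
\end{proof}

\section{The signs}\label{sec:signs}

By \eqref{eq:B1}, $B$ need not descend to $G\times G$. We correct it using a function with the same failure of periodicity.

\begin{lem}\label{lem:theta}
There is a function $\theta:V\to\{\pm1\}$ such that $\theta=1$ on $2V$ and
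\[
\theta(v+m)=\theta(v)\theta(m)\beta(v,m)\qquad\text{for all }v\in V,\ m\in M.
\]
\end{lem}

\begin{proof}
On $M\times M$ the bicharacter $\beta$ is alternating and takes values $\pm1$. Choose a basis $m_1,m_2$ of $M$, and put $\theta_0(im_1+jm_2)=\beta(m_1,m_2)^{ij}$. Then
\[
\theta_0(m'+m)=\theta_0(m')\theta_0(m)\beta(m',m).
\]
Since $\beta(2V,M)=1$, the restriction of $\theta_0$ to $M\cap2V$ is a character, and it is trivial on $2M$. Extend this character to $M/2M$ and multiply $\theta_0$ by the extension. The displayed identity still holds, and now $\theta_0=1$ on $M\cap2V$.

Choose a representative $v_0$ for each coset of $M$. Take $v_0=0$ for $M$ itself, and $v_0\in2V$ whenever the coset meets $2V$. Then $\theta(v_0+m)=\theta_0(m)\beta(v_0,m)$ has both properties.
\end{proof}

\begin{defn}\label{defn:A}
For $g,h,k\in V$, put $\Theta_g(h,k)=\theta(g)\theta(g+h)\theta(g+k)\theta(g+h+k)$ and
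\[
\epsilon_h(g)=\theta(g)\theta(g+2h),\qquad A_g(h,k)=\Theta_g(h,k)B(h,k).
\]
\end{defn}

\begin{thm}\label{thm:solution}
The functions $\epsilon$ and $A$ descend to $G$ and satisfy \textup{(I1)--(I8)}. If $z\in V$ and $2z\in M$, then $\epsilon_z=\beta(\,\cdot\,,2z)$ is a character of $G$.
\end{thm}

\begin{proof}
By Lemma \ref{lem:theta}, adding $m\in M$ to $g$ or $h$ does not change $\epsilon_h(g)$, and $\epsilon_z(g)=\beta(g,2z)$ when $2z\in M$. Adding $m$ to $g$, $h$ or $k$ multiplies $\Theta_g(h,k)$ by $1$, $\beta(k,m)$ or $\beta(h,m)$ respectively. These factors cancel those in \eqref{eq:B1}, so $A$ descends to $G$. We may therefore check each equation with any convenient lifts to $V$.

Equations (I1) and (I4) are immediate from the definitions. Since $\Theta_g(h,0)=1$, equation (I2) follows from \eqref{eq:B4} and $1-n/(d-1)=-1/d$. Equation (I5) is \eqref{eq:B3}. Cancelling repeated factors of $\theta$ gives
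\begin{align*}
\Theta_g(h,k)\Theta_g(-k,h-k)&=\epsilon_{-k}(g+h)\epsilon_{-k}(g+k)\epsilon_{-k}(g+h+k),\\
\Theta_g(h,k)\Theta_{g+h}(h,k)&=\epsilon_h(g)\epsilon_h(g+k).
\end{align*}
The same identities hold with $h$ and $k$ exchanged, and $\Theta_g$ is symmetric. Together with \eqref{eq:B2}, this proves (I6) and (I7).

For (I3), take equal lifts of $g$ and $g'$ if they are equal in $G$, and lift $k$ to $0$ if it is zero in $G$. By \eqref{eq:B3} the left side is
\[
\theta(g)\theta(g+k)\theta(g')\theta(g'+k)\sum_{h\in G}B(k,h-g')\overline{B(k,h-g)}.
\]
The sign is 1 if $g=g'$ or $k=0$. So (I3) follows from Lemma \ref{lem:quadratic}.

For (I8), lift each of $x,y$ to $0$ if it is zero in $G$. In the product of the three $\Theta$'s on the left, the factors $\theta(g+l)$, $\theta(g+x+l)$ and $\theta(g+x+y+l)$ each occur twice. What remains is
\[
\varsigma=\theta(g)\,\theta(g+x+y)\,\theta(g-p)\,\theta(g-p+x)\,\theta(g-q+x)\,\theta(g-q+x+y).
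\]
In the product of the two $\Theta$'s and four $\epsilon$'s on the right, the values of $\theta$ at
\[
g+p+x,\quad g+q+x+y,\quad g+p+q+2x+y,\quad g-p+q+y,\quad g+q+x+2y
\]
each occur twice, and what remains is again $\varsigma$. When $x=y=0$ we have $\varsigma=1$. So (I8) is Lemma \ref{lem:cubic} multiplied by $\varsigma$.
\end{proof}

\section{The principal graphs}\label{sec:graphs}

\subsection{The $3^G$ subfactors}

\begin{lem}\label{lem:graph}
Let $j\in\{1,2\}$. Suppose a unitary fusion category has simple objects $\alpha_g$ and $\alpha_g\rho$, where the invertible objects $\alpha_g$ form a group of order $k$, and $\rho^2\cong\id\oplus\bigoplus_g(\alpha_g\rho)^{\oplus j}$. If $\id\oplus\rho$ is a Q-system, then its principal graph is $3^k$ for $j=1$ and $\Gamma_k$ for $j=2$.
\end{lem}

\begin{proof}
Write $\lambda\iota$ for the free module on an object $\lambda$, so that $\dim(\lambda\iota,\lambda'\iota)=\dim(\lambda,\lambda'\oplus\lambda'\rho)$. The fusion rules give
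\[
\dim(\alpha_g\iota,\alpha_h\iota)=\dim(\alpha_g\iota,\alpha_h\rho\iota)=\delta_{g,h},\qquad
\dim(\alpha_g\rho\iota,\alpha_h\rho\iota)=\delta_{g,h}+j.
\]
So the $\alpha_g\iota$ are distinct simple modules, and $\alpha_g\rho\iota\cong\alpha_g\iota\oplus\kappa_g$, where $\kappa_g$ contains no $\alpha_h\iota$. Moreover $\dim(\kappa_g,\kappa_h)=j$ for all $g,h$. By the Cauchy--Schwarz inequality the $\kappa_g$ are all isomorphic, and since $j\le2$ each is a sum of $j$ distinct simple modules.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3G}]
In Notation \ref{nota} take $r=1$, and
\[
X=\begin{pmatrix}n&1\\1&0\end{pmatrix}\qquad\text{or}\qquad X=\begin{pmatrix}4m-1&2m\\2&1\end{pmatrix}.
\]
In the first case $X+1$ has determinant $n$ and an entry equal to 1, so $G\cong\Z/n$. In the second case $X+1=2\mat{2m}m11$, so $G\cong\Z/2\times\Z/2m$. Theorems \ref{thm:solution} and \ref{thm:Izumi} give the category and a Q-system of dimension $1+d$. Lemma \ref{lem:graph} gives the principal graph.
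\end{proof}

\begin{remark}
Other matrices give no further groups. If $G$ surjects onto $(\Z/a)^2$, then $X\equiv-1$ modulo $a$, and taking determinants gives $a\mid2$.
\end{remark}

\subsection{The 2D2 family}

The next lemma is Izumi's de-equivariantization \cite[\S8]{Izu18}. We include the short argument.

\begin{lem}\label{lem:orbifold}
In the setting of Theorem \ref{thm:Izumi}, suppose that $z\in G$ has order 2, that $\epsilon_z$ is a character, and that $\epsilon_z(z)=1$. Then there is a subfactor planar algebra with principal graph $\Gamma_{n/2}$ whose principal even part has $G/\{0,z\}$ as its group of invertible objects.
\end{lem}

\begin{proof}
Let $U$ be the unitary implementing $\alpha_z$ in the factor $\cM\rtimes_{\alpha_z}\Z/2$. Both $\alpha_g$ and $\rho$ commute with $\alpha_z$, so they extend to this factor by $\tilde\alpha_g(U)=\epsilon_z(g)U$ and $\tilde\rho(U)=U$. Then $\tilde\alpha$ is an action of $G$, and $\tilde\alpha_z=\operatorname{Ad}U$.

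We have $US=SU$ and $UT_g=\epsilon_z(g)T_gU$. Hence $S\in(\id,\tilde\rho^2)$ and $T_g\in(\tilde\alpha_g\tilde\rho,\tilde\rho^2)$, so $\tilde\rho^2\cong\id\oplus\bigoplus_{g\in G}\tilde\alpha_g\tilde\rho$. The Q-system relations involve only $S$, $T_0$ and their images under $\rho$. They therefore also make $\id\oplus\tilde\rho$ a Q-system.

Let $\lambda,\lambda'$ be among the $\alpha_g$ and $\alpha_g\rho$. If $x+yU\in(\tilde\lambda,\tilde\lambda')$ with $x,y\in\cM$, then $x\in(\lambda,\lambda')$ and $y\in(\alpha_z\lambda,\lambda')$. So each $\tilde\lambda$ is simple, and $\tilde\lambda\cong\tilde\lambda'$ exactly when $\lambda'\in\{\lambda,\alpha_z\lambda\}$. Lemma \ref{lem:graph} now applies with $j=2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2D2}]
Let $k$ be even. Take the solution for $G=\Z/2k$ and let $z=k$. By Theorem \ref{thm:solution}, $\epsilon_z$ is a character with values $\pm1$. Since $z\in2G$, we have $\epsilon_z(z)=1$. Lemma \ref{lem:orbifold} gives a subfactor planar algebra with principal graph $\Gamma_k$ and group $\Z/k$.

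If $4\mid k$, we may instead take $G=\Z/2\times\Z/k$ and $z=(0,k/2)\in2G$. The resulting group $\Z/2\times\Z/(k/2)$ is not cyclic, so the two planar algebras are not isomorphic.

Conversely, suppose $\Gamma_k$ is a principal graph, and write the index as $1+d$. Dimensions are given by the Frobenius--Perron eigenvector, which is invariant under graph automorphisms. So the three vertices along each tail have dimensions $1$, $\sqrt{1+d}$ and $d$, and the two remaining vertices have a common dimension $x$. The eigenvector equations are
\[
x\sqrt{1+d}=kd,\qquad (d-1)\sqrt{1+d}=2x.
\]
They give $d^2=2kd+1$, so $d=k+\sqrt{k^2+1}$ is irrational, and
\[
x^2=\frac{kd(d-1)}2=\frac k2+\frac{k(2k-1)}2\,d.
\]
If $\kappa$ is a vertex of dimension $x$, then $\kappa\otimes\overline\kappa$ is a sum of even vertices, each of dimension 1 or $d$. Hence $x^2\in\Z+\Z d$, and $k$ is even.
\end{proof}

\begin{remark}
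For $G=\Z/2\times\Z/2m$ with $m$ even, Lemma \ref{lem:orbifold} also applies to $z=(2m+1,m+1)\in V$, which does not lie in $2G$. Indeed $2z=w(X+1)$ with $w=(1,1)$, so $\epsilon_z(z)=(-1)^{\omega(z,w)}=1$. For $m=2$, an orbifold of this kind is the one that Grossman, Izumi and Snyder relate to the Asaeda--Haagerup subfactor \cite{GIS}.
\end{remark}

\section{The 4442 family}\label{sec:4442}

Take $Y=\mat t110$ and $r=3$ in Notation \ref{nota}. Then $n=t^3+3t$ is even. Let $\vartheta(v)=vY^2$. This preserves $M$, so it acts on $G$.

\begin{lem}\label{lem:Z3}
The automorphism $\vartheta$ of $G$ has order 3 and exactly $t$ fixed points. The function $\theta$ can be chosen so that $\vartheta$ preserves $\epsilon$ and $A$.
\end{lem}

\begin{proof}
On $G$ we have $Y^3=-1$, so $\vartheta^3=1$ and $\vartheta-1=Y^2(1+Y)$. The kernel of $1+Y$ on $G$ has the same order as its cokernel $V/V(1+Y)$, namely $\det(1+Y)=t$. As $t<n$, the order of $\vartheta$ is 3.

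Lemma \ref{lem:symmetry} gives $E\circ\vartheta=E$. The matrix $Y^2$ preserves $\omega$ and commutes with $X$. Being a square in $GL_2(\Z/2)\cong S_3$, it reduces modulo 2 to a power of $(u_1,u_2)\mapsto(u_2,u_1+u_2)$, and this map preserves $u_1v_1+u_2v_2+u_1v_2$ modulo 2. So $\vartheta$ preserves $\beta$, and hence $B$.

If $\theta$ is as in Lemma \ref{lem:theta}, then so is $\theta^*=\theta\cdot(\theta\circ\vartheta)\cdot(\theta\circ\vartheta^2)$. On $V$ we have $\vartheta^3(v)=v+nvX$ with $nvX\in M\cap2V$, so
\[
\frac{\theta^*(\vartheta(v))}{\theta^*(v)}=\frac{\theta(v+nvX)}{\theta(v)}=\beta(v,nvX)=(-1)^{\omega(v,vX)}.
\]
This is a character of $V$, because $\omega(v,wX)+\omega(vX,w)=n\,\omega(v,w)$ is even. A character with values $\pm1$ cancels from both formulas in Definition \ref{defn:A}. So the solution defined by $\theta^*$ is invariant under $\vartheta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:4442}]
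By Lemma \ref{lem:Z3} and Theorem \ref{thm:Izumi}, the group $\Z/3$ acts on $\cC$ fixing the Q-system $Q=\id\oplus\rho$. So $Q$ is a connected Q-system of dimension $1+\xi^3$ in the equivariantization $\cC^{\Z/3}$, and its module category there is $(\cC_Q)^{\Z/3}$.

The action on the graph $3^n$ fixes the centre and permutes the legs as $\vartheta$ permutes $G$. Thus it fixes a subtree $3^t$, and it has $(n-t)/3=t(t^2+2)/3$ free orbits of legs.

In the equivariantization, each fixed vertex gives three simple objects, differing by characters of $\Z/3$, and each free orbit of vertices gives one. An edge between fixed vertices corresponds to a one-dimensional morphism space, so it gives a perfect matching between the two triples. The fixed subtree therefore lifts to three disjoint copies of $3^t$. By Frobenius reciprocity, a free orbit of legs gives a single path on three vertices, whose inner end is joined once to each of the three objects over the centre. The resulting graph is connected, and it is $\Delta_t$.
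\end{proof}

{\footnotesize
\begin{thebibliography}{MP15b}
\bibitem[AMP23]{AMP} Afzaly, Morrison and Penneys, \emph{The classification of subfactors with index at most $5\frac14$}, Mem. Amer. Math. Soc. 284 (2023), arXiv:1509.00038.
\bibitem[EG11]{EG} Evans and Gannon, \emph{The exoticness and realisability of twisted Haagerup--Izumi modular data}, Comm. Math. Phys. 307 (2011).
\bibitem[GI15]{GI} Grossman and Izumi, \emph{Drinfeld centers of fusion categories arising from generalized Haagerup subfactors}, arXiv:1501.07679.
\bibitem[GIS18]{GIS} Grossman, Izumi and Snyder, \emph{The Asaeda--Haagerup fusion categories}, J. Reine Angew. Math. 743 (2018), arXiv:1501.07324.
\bibitem[GRW26]{GRW} Garoufalidis, Radchenko and Wheeler, \emph{Real quadratic fields and finite quantum dilogarithms II: traces of quantum modular cocycles}, arXiv:2611.12257.
\bibitem[GSY26]{GSY} Gannon, Schopieray and Yadav, \emph{On Haagerup--Izumi fusion categories}, arXiv:2609.25185.
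\bibitem[Hua26]{Huang} Huang, \emph{Cyclic Haagerup--Izumi fusion categories at every odd order}, arXiv:2609.15986.
\bibitem[Izu01]{Izu01} Izumi, \emph{The structure of sectors associated with Longo--Rehren inclusions II. Examples}, Rev. Math. Phys. 13 (2001).
\bibitem[Izu17]{Izu17} Izumi, \emph{A Cuntz algebra approach to the classification of near-group categories}, arXiv:1512.04288.
\bibitem[Izu18]{Izu18} Izumi, \emph{The classification of $3^n$ subfactors and related fusion categories}, Quantum Topol. 9 (2018), arXiv:1609.07604.
\bibitem[MP15a]{MPspoke} Morrison and Penneys, \emph{Constructing spoke subfactors using the jellyfish algorithm}, Trans. Amer. Math. Soc. 367 (2015), arXiv:1208.3637.
\bibitem[MP15b]{MP} Morrison and Penneys, \emph{2-supertransitive subfactors at index $3+\sqrt5$}, J. Funct. Anal. 269 (2015).
\bibitem[RW26a]{RW} Radchenko and Wheeler, \emph{Real quadratic fields and finite quantum dilogarithms I}, arXiv:2609.21892.
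\bibitem[RW26b]{RWStark} Radchenko and Wheeler, preprint on the rank one Stark conjectures for real quadratic fields (2026), cited here through \cite[\S1.2]{GRW}.
\bibitem[SWY26]{SWY} Schopieray, Wang and Yu, \emph{Stretched near-groups}, arXiv:2611.11240.
\bibitem[Yam08]{Yam} Yamamoto, \emph{On Kronecker limit formulas for real quadratic fields}, J. Number Theory 128 (2008).
\end{thebibliography}
}

\end{document}
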